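\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\qedsymbol}{$\blacksquare$}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\DD}{\mathcal{D}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{The maximal degree of an extendable Calabi-Yau threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth Calabi-Yau threefold of degree greater than $1935$ in projective space is not extendable. No assumption is made on the Picard rank, on the divisibility of the polarization, or on generality in moduli. The bound is sharp, and the polarized threefolds attaining it are the smooth Weierstrass fibrations over $\PP^2$ with the polarization $5\sigma+18h$, where $\sigma$ is the zero section and $h$ is the pullback of a line. This is the counterpart for Calabi-Yau threefolds of Prokhorov's bound $72$ for $K3$ surfaces. The proof bounds the degree of the leaves of a foliation in terms of its slopes, and uses this to show that an extension of large degree is fibered in del Pezzo surfaces.
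\end{abstract}

\maketitle

\section{Introduction}

\begin{definition}
A smooth nondegenerate variety $X\subset\PP^N$ is \emph{extendable} if it is the scheme-theoretic intersection of $\PP^N$ with a variety $W\subset\PP^{N+1}$ of dimension $\dim X+1$ which is smooth along $X$ and is not a cone. We call $W$ an \emph{extension} of $X$.
\end{definition}

We work over $\mathbb C$. A Calabi-Yau threefold is a smooth projective threefold with trivial canonical bundle.

A basic problem on extendability (see the survey \cite{Lop}) is to find the degree beyond which no variety of a given class extends. For general prime $K3$ surfaces this was done in \cite{CLM}. For arbitrary $K3$ surfaces the answer is $72$, by Prokhorov's theorem \cite{Pro}, and for Enriques surfaces it is $32$ \cite{KLM}. In dimension three, Bangere and Mukherjee \cite{BM} considered general deformations of Calabi-Yau double covers of the $17$ families of Fano threefolds of Picard rank one. By degeneration to ribbons they gave, family by family, a multiple of the ample generator from which on the general member does not extend. In this article we solve the problem for all Calabi-Yau threefolds.

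The normalization of an extension of a Calabi-Yau threefold is a Gorenstein Fano fourfold with isolated canonical singularities (Lemma \ref{fano}). Birkar \cite{Bir} gave an explicit but very large bound for the degree of canonical Fano fourfolds. For $\QQ$-factorial Gorenstein canonical Fano fourfolds of Picard rank one, Bie and Yu \cite{BY} recently proved the sharp bound $3528$, and the sharp bound $1024$ when the singularities are isolated. By the Lefschetz theorem of \cite{RS}, the latter result shows that extendable Calabi-Yau threefolds of Picard rank one have degree at most $1024$. In higher Picard rank the answer is different.

\subsection{Extendability in large degree}
Let $X\to\PP^2$ be a smooth Weierstrass fibration $y^2=x^3+ax+b$, with $a$ and $b$ forms of degrees $12$ and $18$. Let $\sigma$ be the zero section and $h$ the pullback of a line. The divisor $6\sigma+18h$ maps $X$ onto an anticanonical section of $\PP(1,1,1,6,9)$. This section is singular, because $\sigma$ is contracted to a point of the singular line of the fourfold. Projection from that point restores $\sigma$ and contracts the line, and the result is an extension of $X$ itself.

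\subsection{Non-extendability in larger degree}
We start from the jet estimate of Lyu and Zhang \cite{LZ}, in the form given by Bie and Yu \cite{BY}. It shows that the tangent sheaf of a Fano variety of large degree is very unstable. From \cite{BY} we also take the plan of studying the resulting foliations rank by rank and comparing their slopes by majorization. In place of the hypothesis on the Picard rank we use a bound for the degree of the leaves (Theorem \ref{leaf}) and a bound for their sectional genus (Lemma \ref{adjoint}). These lead to a fibration in del Pezzo surfaces. We then estimate the degree by slicing along the fibration, as is done for threefolds in \cite{JZZ}. The fiber contributes a factor of at most $215$ and the base a factor of at most $9$.

\begin{theorem}[see Proposition \ref{example}, Theorems \ref{bound} and \ref{equality}]\label{main}
Let $X\subset\PP^N$ be a Calabi-Yau threefold.
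\begin{enumerate}
\item If $\deg X>1935$, then $X$ is not extendable.
\item If $\deg X=1935$ and $X$ is extendable, then $X$ is a smooth Weierstrass fibration over $\PP^2$ and $\OO_X(1)=\OO_X(5\sigma+18h)$.
\item Every smooth Weierstrass Calabi-Yau threefold over $\PP^2$ is embedded by $|5\sigma+18h|$ as an extendable threefold of degree $1935$ in $\PP^{373}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item A Gorenstein Fano fourfold $W$ with isolated canonical singularities and $-K_W$ very ample satisfies $(-K_W)^4\le1935$. This bound is sharp.
\item The cone over a Calabi-Yau threefold $X\subset\PP^N$ of degree greater than $1935$ has no smoothing in $\PP^{N+1}$.
\end{enumerate}
\end{corollary}

Let us compare with $K3$ surfaces. There the maximal degree $72$ is attained by the sextic double plane in $\PP(1,1,1,3)$. Projecting $\PP(1,1,4,6)$ from a point of its singular curve gives only Karzhemanov's threefold of degree $70$ \cite{Kar}. Our example is the four-dimensional version of that projection, and the order is now reversed: the octic double solid in $\PP(1,1,1,1,4)$ has degree $1024$, little more than half of the maximum.

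\section{Main result on the leaves of a foliation}

\noindent\textbf{Notation.} We follow \cite{KM} for singularities of pairs, and we use the same letter for a $\QQ$-Cartier divisor and its pullbacks. Let $V$ be a normal projective variety of dimension $n\ge2$ and $H$ an ample $\QQ$-Cartier divisor.
\begin{enumerate}
\item[(a)] The \emph{slopes} $\mu_1\ge\dots\ge\mu_r$ of a torsion-free sheaf of rank $r$ are the numbers
$$\frac{c_1(Q)\cdot H^{n-1}}{\rk Q\cdot H^n},$$
where $Q$ runs through its Harder-Narasimhan factors and each number is repeated $\rk Q$ times.
\item[(b)] A \emph{general curve} $C\subset V$ is a general complete intersection of members of $|kH|$, with $k$ large and divisible. It avoids any given subset of codimension two. By the Mehta-Ramanathan-Flenner theorem, the Harder-Narasimhan filtration of a given sheaf restricts to that of its restriction to $C$.
\item[(c)] A foliation $\FF\subseteq T_V$ is \emph{positive} if all its slopes are positive. Its leaves are then algebraic, and the closure of a general leaf is rationally connected (\cite{BMc}, \cite[Theorem 1]{KST}). A term $\FF$ of the Harder-Narasimhan filtration of $T_V$ with positive slopes is a foliation, since there is no nonzero map $\bigwedge^2\FF\to T_V/\FF$.
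\end{enumerate}

Part (1) of the next theorem is the estimate of \cite[\S3]{BY}, which builds on \cite{LZ}. Part (2) comes from running the same argument on a family of leaves and adding a Khovanskii-Teissier inequality.

\begin{theorem}\label{leaf}
Let $\FF\subseteq T_V$ be a positive foliation with slopes $\mu_1,\dots,\mu_r$, and let $S$ be the closure of a general leaf.
\begin{enumerate}
\item If $r=n$, then $H^n\le\left(\frac{n+1}{n}\right)^n(\mu_1\cdots\mu_n)^{-1}$.
\item If $r<n$, then $H^r\cdot S\le(\mu_1\cdots\mu_r)^{-1}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $v=H^r\cdot S$. Let $\mathcal G\subseteq V\times V$ be the closure of the set of pairs of points lying on a common general leaf. It is irreducible of dimension $n+r$, and symmetric. Let $C$ be a general curve and $\delta=H\cdot C$. By Bertini's theorem, $\mathcal G_C=\mathcal G\cap(C\times V)$ is reduced and irreducible.

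The foliation is regular along $C$. The local leaves through the points of $C$ therefore form a complex manifold of dimension $r+1$ inside $\mathcal G_C$. This manifold contains the diagonal copy of $C$ with normal bundle $\FF|_C$, and it lifts to an open subset of the normalization of $\mathcal G_C$. Resolving singularities away from it, we get a smooth projective variety $Z$, a fibration $p:Z\to C$, and a section $s\subset Z$ with normal bundle $\FF|_C$. We pull $H$ back to $Z$ by the second projection.

For divisible $m$ let $\mathcal E_m=p_*\OO_Z(mH)$. As $H$ is nef, asymptotic Riemann-Roch gives
$$\rk\mathcal E_m=\frac{v\,m^r}{r!}+O(m^{r-1}),\qquad \deg\mathcal E_m=\frac{(H^{r+1}\cdot Z)\,m^{r+1}}{(r+1)!}+O(m^r).$$
Filter $\mathcal E_m$ by the order of vanishing along $s$. The graded pieces embed in the bundles $\Sym^j\FF^*|_C\otimes\OO_C(mH)$. Refine the filtration using the Harder-Narasimhan factors $Q_i$ of $\FF|_C$. The new graded pieces embed in the semistable bundles $\bigotimes_i\Sym^{j_i}Q_i^*\otimes\OO_C(mH)$, one for each tuple $(j_i)$. Hence there is a set $A_m\subset\mathbb Z_{\ge0}^r$ of cardinality $\rk\mathcal E_m$ with
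$$\deg\mathcal E_m\le\delta\sum_{a\in A_m}\Big(m-\sum_i a_i\mu_i\Big).$$
The right side is largest when $A_m$ consists of the points of smallest weight $\sum a_i\mu_i$. Asymptotically these fill the simplex $\sum a_i\mu_i\le m(v\prod\mu_i)^{1/r}$, on which the mean weight is $r/(r+1)$ times the maximal weight. Letting $m\to\infty$, we obtain
\begin{equation}\label{jet}
\frac{H^{r+1}\cdot Z}{v\delta}\le r+1-r\,(v\mu_1\cdots\mu_r)^{1/r}.
\end{equation}
For $r=n$ the left side is zero, which gives (1).

Let $r<n$, and let $H_1,H_2$ be the two pullbacks of $H$ to $\mathcal G$. The sequence $b_j=H_1^jH_2^{n+r-j}\cdot\mathcal G$ is log-concave by the Khovanskii-Teissier inequalities \cite[\S1.6]{Laz}. By symmetry $b_r=b_n=vH^n$, so $b_{n-1}\ge vH^n$. This says that $H^{r+1}\cdot Z\ge v\delta$, and \eqref{jet} gives (2).
\end{proof}

\begin{corollary}\label{half}
If $V$ has canonical singularities and $H=-K_V$, then every saturated subsheaf of rank one of $T_V$ has slope at most $1/2$.
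\end{corollary}

\begin{proof}
If the slope is positive, the leaves form a covering family of rational curves. A general one is free on a resolution, so it has $H$-degree at least $2$. Now apply Theorem \ref{leaf}(2).
\end{proof}

\section{Fano fourfolds extending Calabi-Yau threefolds}

Let $W\subset\PP^{N+1}$ be an extension of a Calabi-Yau threefold and $L$ its hyperplane class. The singular locus of $W$ misses a hyperplane, so it is finite. By a \emph{smooth section} we mean a smooth hyperplane section disjoint from $\Sing W$. Every smooth section is a Calabi-Yau threefold of degree $L^4$. The first lemma is of a familiar kind; compare \cite{Ish} in dimension three.

\begin{lemma}\label{fano}
The normalization of $W$ has Gorenstein canonical singularities and anticanonical class $L$.
\end{lemma}

\begin{proof}
Let $Y\to W$ be a resolution which is an isomorphism over the smooth locus. Suppose that $Y$ has a holomorphic $3$-form $\omega\ne0$. By Kawamata-Viehweg vanishing $H^3(Y,-L)=0$. By Hodge symmetry, the restriction of $\omega$ to any smooth section is then nonzero, and hence nowhere zero.

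At a general point $x$, the kernel of $\omega$ spans a line $\ell_x\subset\PP^{N+1}$ tangent to $W$. Suppose that $\ell_x$ misses $\Sing W$. Then a general hyperplane containing $\ell_x$ cuts a smooth section, because tangency at a given point of $\ell_x$ imposes at least three conditions. On this section $\omega$ vanishes at $x$, which is impossible. So the general $\ell_x$ passes through a fixed singular point. Projection from that point is not generically finite, and $W$ is a cone, a contradiction.

Thus $H^1(K_Y)=H^3(\OO_Y)^*=0$, and the $3$-form of a smooth section $X$ lifts to a section of $K_Y+L$. Its divisor is disjoint from $X$, hence exceptional over $W$. The lemma follows.
\end{proof}

From now on $W$ denotes the normalization. It is rationally connected, and a small $\QQ$-factorialization $\widehat W\to W$ is a Mori dream space \cite[Corollary 1.3.2]{BCHM}.

A \emph{model} of $W$ is a birational contraction $W\dashrightarrow W'$ onto a normal projective variety on which $H=-K_{W'}$ is $\QQ$-Cartier. Let $X$ be a smooth section which is not contracted, with image $X'\in|H|$. The pairs $(W,X)$ and $(W',X')$ are defined by the same rational $4$-form, so they are crepant. We use three consequences.
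\begin{enumerate}
\item[(M1)] The pair $(W',X')$ is canonical and plt. In particular $W'$ is canonical and $X'$ is normal.
\item[(M2)] The residue of the $4$-form is holomorphic on $X$, so the different on $X'$ vanishes. Hence $W'$ is smooth at the codimension one points of $X'$, and $X'$ is canonical and crepant to $X$, with $K_{X'}\sim0$.
\item[(M3)] On a common resolution, $H-L$ is $\QQ$-linearly equivalent to an effective divisor. If $H$ is ample, then $H^r\cdot S\ge L^r\cdot S$ for every $r$-dimensional subvariety $S$ through a general point.
\end{enumerate}

\begin{lemma}\label{adjoint}
Let $W'$ be a model with $H$ ample. Let $\FF$ be a positive foliation of rank $r<4$ on $W'$, and let $f=\mu_1+\dots+\mu_r$ be the sum of its slopes. Let $\widetilde S$ be a resolution of the closure of a general leaf which maps to $W$. Then $f\le1$. If $1-f<\mu_r$, then $h^0(K_{\widetilde S}+L)=1$.
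\end{lemma}

\begin{proof}
Take $p:Z\to C$ and $s$ as in the proof of Theorem \ref{leaf}. The map $W'\dashrightarrow W$ is an isomorphism near $C$. After blowing up away from $s$, we may assume that $Z$ maps to $W$. The bundle $\mathcal H=p_*\OO_Z(K_{Z/C}+L)$ is nef. This follows from Fujita's semipositivity theorem \cite{Fuj}, applied to the double cover of $Z$ branched along a smooth member of $|2L|$.

Near $s$, the line bundle $K_{Z/C}+L$ is the pullback of $\mathcal N=\det(T_{W'}/\FF)$. Frames of $\mathcal N$ pulled back from local leaf spaces define a flat connection along the leaves, the Bott connection. Taking the value and the derivative along the fibers at $s$ gives $\OO_C$-linear maps
$$\mathcal H\to\mathcal N|_C,\qquad \mathcal H\to(\FF^*\otimes\mathcal N)|_C .$$
The trivialization of $K_W+L$ induces on a general fiber $\widetilde S$ a section $\vartheta$ of $K_{\widetilde S}+L$, which is flat and nonzero near $s$. So the first map is nonzero, and since $\mathcal H$ is nef, $1-f\ge0$.

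If $h^0(K_{\widetilde S}+L)\ge2$, some section divided by $\vartheta$ is a nonconstant function on $\widetilde S$. Its differential is nonzero at a general point, so the second map is nonzero. The largest slope $1-f-\mu_r$ of its target is then nonnegative.
\end{proof}

\begin{proposition}\label{dichotomy}
Suppose that $L^4\ge1935$, and let $W'$ be a model with $H$ ample. Then one of the following holds.
\begin{enumerate}
\item Some resolution of $W$ maps onto a surface so that the general fiber $\widetilde S$ is a rational surface with $L^2\cdot\widetilde S\le6$ and $h^0(K_{\widetilde S}+L)=1$.
\item There is a pencil on $W'$ whose general member $S$ is irreducible, with $H^3\cdot S<41$.
\end{enumerate}
\end{proposition}

\begin{proof}
By (M3), $H^4\ge1935$. Let $\mu_1,\dots,\mu_4$ be the slopes of $T_{W'}$; their sum is $1$. Lemma \ref{adjoint}, applied to the positive part of the Harder-Narasimhan filtration, shows that $\mu_4\ge0$.

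Suppose that $\mu_1\mu_2>1/7$. Then $\mu_1+2\mu_2>2\sqrt{2/7}>1$, so $\mu_3\le1-\mu_1-\mu_2<\mu_2$. The filtration therefore has a term of rank two. Its leaves have degree less than $7$ by Theorem \ref{leaf}, and Lemma \ref{adjoint} gives (1).

Suppose that $\mu_1\mu_2\le1/7$. Then $\mu_1\le1/2$: this is clear if $\mu_1=\mu_2$, and is Corollary \ref{half} otherwise. From $(\frac12-\mu_1)(\frac12-\mu_2)\ge0$ we get $\mu_1+\mu_2\le11/14$.

If $\mu_4\ge1/16$, the vector of slopes is majorized by $(\frac12,\frac27,\frac{17}{112},\frac1{16})$. The product is Schur-concave, so $\prod\mu_i\ge17/12544$. Theorem \ref{leaf}(1) then gives $H^4<1802$, a contradiction. Hence $\mu_4<1/16$ and $\mu_3\ge\frac3{14}-\mu_4>\mu_4$, so the filtration has a term $\FF$ of rank three. As $W'$ is rationally connected, the leaves of $\FF$ form a linear pencil.

Let $S$ be a general member and $v=H^3\cdot S$. The differential of the map to $\PP^1$ embeds $T_{W'}/\FF$ in $\OO(2S)$, so $\mu_4\le2v/1935$. The vector $(\mu_1,\mu_2,\mu_3)$ is majorized by $(\frac12,\frac27,\frac3{14}-\mu_4)$, so Theorem \ref{leaf}(2) gives $v(\frac3{14}-\mu_4)\le7$. Therefore
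$$v<47\qquad\text{and}\qquad v\Big(\frac3{14}-\frac{2v}{1935}\Big)\le7.$$
The last expression increases on $[41,47]$ and exceeds $7$ at $v=41$. So $v<41$.
\end{proof}

To show that (1) always holds we need a lemma on surfaces.

\begin{lemma}\label{surface}
Let $U$ be a projective surface with du Val singularities, and $A$ a general member of a pencil of ample Weil divisors. Let $\widehat U\to U$ be a resolution on which the pullback of $A$ is $\widehat M+\sum a_EE$, where $\widehat M$ moves in a free pencil and $\sum a_EE$ is fixed. Let $k_E$ be the discrepancy of $E$. Then some $E$ satisfies
$$\widehat M\cdot E>0\qquad\text{and}\qquad a_E\ge\max\{1/2,\,k_E\}.$$
In particular $A^2\ge A\cdot\widehat M\ge1/2$.
\end{lemma}

\begin{proof}
Let $M$ be the image of $\widehat M$ on the minimal resolution of $U$. If the pencil of $M$ has a base point, some curve $E$ over that point meets $\widehat M$. By adjunction, $\ord_EM-k_E$ is the multiplicity of the conductor of $\widehat M\to M$ at a point of $E\cap\widehat M$. So $a_E\ge\ord_EM\ge k_E\ge1$.

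Otherwise $M^2=0$. Since $A\cdot M>0$, the curve $M$ meets a fixed component $E$ on the minimal resolution, and $k_E=0$. If $E$ is not exceptional, then $a_E$ is a positive integer. If $E$ is a $(-2)$-curve, then $0=A\cdot E\ge1-2a_E$.
\end{proof}

\begin{proposition}\label{nopencil}
If $L^4\ge1935$, then alternative (1) of Proposition \ref{dichotomy} holds.
\end{proposition}

\begin{proof}
Suppose not. Taking $W'=W$, we get a pencil with $L^3\cdot S\le40$. Let $\tau_0$ be the largest number such that $L-\tau_0S$ is pseudoeffective on $\widehat W$. Since $S$ moves,
$$h^0(mL-jS)-h^0(mL-(j+1)S)\le h^0(S,mL)\qquad(j\ge0).$$
Hence $L^4\le4\tau_0L^3\cdot S\le160\tau_0$, so $\tau_0>12$.

Run a minimal model program for $L-tS$ with $t>\tau_0$. It ends with a $\QQ$-factorial model $W'$ and an extremal contraction of fiber type. A general fiber $G$ is a canonical Fano variety with $-K_G\equiv\tau S|_G$ for some $\tau\ge\tau_0>12$. If $G$ is a curve, then $\tau\le2$. If $G$ is a surface, then $K_G$ is Cartier and $\tau\le K_G^2\le9$. Two cases remain. In both, $X$ is a general smooth section.

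\smallskip
\noindent\textbf{The case $\dim G=3$.} Write $S$ for $S|_G$. Stein factorization only increases $\tau$, so we may assume that $S$ is irreducible. Let $\nu_1\ge\nu_2$ be the slopes, with respect to $-K_G$, of the foliation defined by the pencil. As above, $\nu_1+\nu_2\ge1-2/\tau$. By Corollary \ref{half}, either $\nu_1=\nu_2$ or $\nu_1\le1/2$. In both cases $\nu_2>0$ and $\nu_1\nu_2\ge\frac12(\frac12-\frac2\tau)$.

By (M2), $X'\cap G$ is a du Val surface, and $S$ restricts on it to an ample Weil divisor $A$ moving in a pencil. Theorem \ref{leaf}(2) gives
$$\tau A^2=K_G^2\cdot S\le\frac{4\tau}{\tau-4}.$$
So $A^2<1/2$, contradicting Lemma \ref{surface}.

\smallskip
\noindent\textbf{The case $G=W'$.} Now $W'$ has Picard rank one. Proposition \ref{dichotomy} gives a pencil on $W'$, possibly a new one, with $H^3\cdot S<41$. Hence
\begin{equation}\label{small}
H^2\cdot S^2=(H^3\cdot S)^2/H^4<1.
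\end{equation}
The corresponding pencil on $W$ cuts on $X$ a pencil without fixed components. Its general member $\Sigma$ has $L^2\cdot\Sigma\le40$. The Hodge index theorem gives $L\cdot\Sigma^2\le1600/1935<1$. Since $X$ is smooth, this pencil has no base points. So $\Sigma$ is a smooth surface with $K_\Sigma\sim0$.

Let $\widetilde X$ be a common resolution of $X$ and $X'$. Write the pullback of $A=S|_{X'}$ as $\widetilde\Sigma+\widetilde D$, where $\widetilde\Sigma$ is the preimage of $\Sigma$ and $\widetilde D\ge0$ is fixed. The divisor $\widetilde D|_{\widetilde\Sigma}$ is nef, and so is its pushforward $D$ to $\Sigma$. By (M3),
$$H^2\cdot S^2=H\cdot A^2\ge H\cdot A\cdot\widetilde\Sigma\ge L\cdot A\cdot\widetilde\Sigma=L\cdot D.$$
We show that $L\cdot D\ge1$, which contradicts \eqref{small}.

Apply Lemma \ref{surface} to a general very ample divisor on $X'$. It yields a prime divisor $E\subset\widetilde X$ dominating $\PP^1$, whose coefficient in $\widetilde D$ is at least $\max\{1/2,k\}$. Here $k$ is the discrepancy of $E$ over $X'$, or equivalently over $X$.

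If $k\ge1$, then $E$ cuts on $\widetilde\Sigma$ a curve lying over a point $x\in\Sigma$, with discrepancy $k$. By the negativity lemma, the pullback of $D$ is at least $\widetilde D|_{\widetilde\Sigma}$. So $(\Sigma,D)$ is not terminal at $x$, and $L\cdot D\ge\operatorname{mult}_xD\ge1$ by \cite[Theorem 4.5]{KM}.

If $k=0$, then $E$ is a divisor on $X$, so $D$ has a component $\Gamma$ with coefficient $a\ge1/2$. We are done unless $\Gamma$ is a line. In that case $\Gamma^2=-2$, and a general hyperplane through $\Gamma$ contains no other component of $D$. As $D$ is nef,
\[L\cdot(D-a\Gamma)\ge\Gamma\cdot(D-a\Gamma)\ge2a\ge1.\qedhere\]
\end{proof}

\begin{theorem}\label{fibration}
Suppose that $L^4\ge1935$. Then there are a small $\QQ$-factorial modification $W_1$ of $W$ and a morphism $g:W_1\to B_1$ onto a normal surface with the following property. The general fiber $S$ is a del Pezzo surface with du Val singularities and degree $3\le d\le6$, the hyperplane system has no base points on $S$, and $S\not\cong\PP(1,2,3)$.
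\end{theorem}

\begin{proof}
Let $Y\to B'$ be the fibration given by Proposition \ref{nopencil}. A general member of $|L|$ on $\widetilde S$ has genus $h^0(K_{\widetilde S}+L)=1$, so $L\cdot(K_{\widetilde S}+L)=0$. Write $K_Y+L\sim\sum k_iE_i$, the sum being over the exceptional divisors of $Y\to W$. It follows that $L\cdot E_i\cdot\widetilde S=0$ if $k_i>0$. The same holds if $k_i=0$, since then $E_i$ lies over the finite set $\Sing W$.

Pull back an ample divisor from $B'$ and push it to $\widehat W$. The result is movable, so it is semiample on a small modification $W_1$, where it defines a fibration $g$. We may assume that $Y$ dominates $W_1$. By the previous paragraph, the pullback of this divisor to $\widetilde S$ has $L$-degree zero. So $\widetilde S$ is contracted, and $g$ is birational to $Y\to B'$.

The morphism $\widetilde S\to S$ contracts only curves of $L$-degree zero. It contracts all of them, since otherwise they would sweep out a divisor of $W_1$ contracted in $W$. Hence $S$ is a du Val del Pezzo surface with $-K_S=L|_S$. It maps birationally onto its image in $\PP^{N+1}$, so $d\ge3$. A crepant curve over a singular point of $S$ sweeps out a divisor with $k_i=0$. Thus $\Sing S$ maps into $\Sing W$.

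Suppose that $S\cong\PP(1,2,3)$. The line through its two singular points maps onto a line in $\PP^{N+1}$ joining two points of a fixed finite set. This line is therefore independent of $S$. A general smooth section $X$ is then covered by irreducible curves of degree $6$ through one point. No nonzero section of $mL$ on $X$ vanishes there to order greater than $6m$. So $\deg X\le216$, a contradiction.
\end{proof}

\section{Valuations on del Pezzo surfaces}

In this section $S\not\cong\PP(1,2,3)$ is a du Val del Pezzo surface of degree $3\le d\le6$, and $L=-K_S$. We recall two facts.
\begin{enumerate}
\item[(a)] The divisor $L$ is very ample. For $d=3,4,5,6$, the singularities of $S$ form a root subsystem of $E_6$, $D_5$, $A_4$, $A_2+A_1$ respectively. For $d=6$ the type $A_2+A_1$ occurs only on $\PP(1,2,3)$ (see \cite{HW}, \cite[Chapter 8]{Dol}).
\item[(b)] If $d=6$, then $(S,\frac14D)$ is log canonical for every effective $D\sim_\QQ L$ \cite{PW}. This is where $\PP(1,2,3)$ must be excluded.
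\end{enumerate}

By a \emph{valuation} we mean $v=\ord_E/A_E$, where $E$ is a prime divisor over $S$ with log discrepancy $A_E$. For $t\ge0$ let $\vol(t)$ be the volume of $L-tA_EE$ on a resolution extracting $E$. Let $T$ be the point where it becomes zero. For $\theta\in(0,\infty]$ put
$$J_\theta(v)=12\int_0^T\min\{t,\theta\}\vol(t)\,dt .$$

\begin{proposition}\label{dP}
\begin{enumerate}
\item For every valuation $v$, the number $J_\infty(v)$ is at most the entry in the last row of the following table.
\begin{center}
\begin{tabular}{c|cccc}
\hline
degree $d$ & $3$&$4$&$5$&$6$\\ \hline\hline
bound for $v(\mathfrak m_p)$, $p\in S$ & $3$&$2$&$1$&$1$\\ \hline
bound for $J_\infty(v)$ & $189$&$208$&$215$&$212$\\ \hline
\end{tabular}
\end{center}
\item If $\theta<6$, then $\sup_vJ_\theta(v)<215$.
\item If $d=5$ and $D\sim_\QQ L$ is effective with $v(D)\ge6$, then $D$ is five times a line.
\end{enumerate}
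\end{proposition}

\begin{proof}
Put $\eta=v(\mathfrak m_p)$ if $v$ is centered at a point $p$, and $\eta=0$ if $E$ is a curve on $S$. At a smooth point $\eta\le1/2$. At a du Val point, $\mathfrak m_p$ pulls back to the ideal of the fundamental cycle, whose support has normal crossings. So $\eta$ is at most the largest coefficient of that cycle. This gives the middle row of the table. We claim:
\begin{equation}\label{nadel}
\text{every effective $D\sim_\QQ L$ with $v(D)>1+\eta$ has a coefficient greater than $1$.}
\end{equation}
This is clear if $E$ lies on $S$. Otherwise put $c=(1+\eta)/v(D)<1$, and let $\mathcal J$ be the multiplier ideal of $(S,cD)$. Its local sections at $p$ satisfy $v>\eta$, so $\mathcal J_p\subsetneq\mathfrak m_p$. By Nadel vanishing $H^1(S,\mathcal J)=0$, so $h^0(\OO_S/\mathcal J)\le1$. Hence $\mathcal J$ vanishes along a curve, which proves \eqref{nadel}.

For $0\le t<T$, let $P_t$ be the positive part of the Zariski decomposition of $L-tA_EE$, and put $e(t)=L\cdot P_t$. Thus $d-e(t)$ is the degree of the fixed part on $S$ of the divisors $D\sim_\QQ L$ with $v(D)\ge t$. The function $e$ is concave and nonincreasing. It equals $d$ for $t\le\eta$, because $L$ is very ample. It is at most $d-1$ for $t>1+\eta$, by \eqref{nadel}, because the nef and big class $P_t$ has effective representatives with arbitrarily small coefficients.

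From $\vol'(t)=-2A_EP_t\cdot E$ we get $\vol(t)=e(t)+\frac t2\vol'(t)$. Hence
\begin{equation}\label{vole}
\vol(t)=2t^2\int_t^Te(x)x^{-3}\,dx\qquad(t>0).
\end{equation}
For $0\le y\le d$ put $\lambda(y)=\sup\{t<T: e(t)\ge d-y\}$. Fubini's theorem gives
$$J_\infty(v)=6\int_0^Tt\,e(t)\,dt=3\int_0^d\lambda(y)^2\,dy.$$
The function $\lambda$ is concave and nondecreasing, with $\lambda(0)\ge\eta$ and $\lambda(1)\le1+\eta$. A supporting line at $y=1$ therefore gives
\begin{equation}\label{line}
\lambda(y)\le1+\eta+\kappa(y-1)\qquad\text{for some }\kappa\in[0,1].
\end{equation}
The integral of the square of the right side is convex in $\kappa$, so
$$J_\infty(v)\le\max\{3d(1+\eta)^2,\ (d+\eta)^3-\eta^3\}.$$
This proves (1) for $d\le5$. For $d=6$ we have $T\le4$ by (b). Then $\lambda\le2$ on $[0,1]$ and $\lambda\le\min\{1+y,4\}$ on $[1,6]$. So $J_\infty(v)\le12+56+144=212$.

For (2) we may assume $d=5$. Suppose that $J_\theta(v_i)\to215$, so that also $J_\infty(v_i)\to215$. By \eqref{line}, $\lambda_i\to1+y$ in $L^1[0,5]$. Hence $e_i$, extended by zero, tends to $\min\{5,6-t\}$ in $L^1[0,6]$. By \eqref{vole}, the functions $\vol_i$ converge on $(0,6)$ to a positive function. So $J_\infty(v_i)-J_\theta(v_i)$ does not tend to zero, a contradiction.

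In (3), the center of $v$ is a point $p$, since $D$ has degree $5$. Let $\Gamma$ be a general hyperplane section through $p$. For rational $a\in(\frac15,1)$ we have
$$v(aD+(1-a)\Gamma)\ge6a+(1-a)\eta>1+\eta,$$
because $\eta\le1$. By \eqref{nadel}, $D$ has a coefficient greater than $1/a$. So $D$ has a coefficient at least $5$, and (3) follows.
\end{proof}

\section{Applications to extendability of Calabi-Yau threefolds}

\subsection{Extendability of Weierstrass threefolds}

\begin{proposition}\label{example}
Let $\pi:X\to\PP^2$ be a smooth Weierstrass Calabi-Yau threefold. Then $L=5\sigma+18h$ embeds $X$ as an extendable threefold of degree $1935$ in $\PP^{373}$.
\end{proposition}

\begin{proof}
We have $\sigma^3=9$, $\sigma^2h=-3$ and $\sigma h^2=1$, so $L^3=1125-4050+4860=1935$. The divisor $L$ is very ample on the fibers, and
$$\pi_*\OO_X(L)=\OO(18)\oplus\OO(12)\oplus\OO(9)\oplus\OO(6)\oplus\OO(3),$$
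with generators $1,x,y,x^2,xy$. So $L$ is very ample and $h^0(L)=374$.

The equation $y^2=x^3+axz^4+bz^6$ places $X$ in the smooth locus of a toric $\PP(1,2,3)$-bundle over $\PP^2$, with normal bundle $6\sigma+18h$. Let $V$ be the blowup of this bundle along the surface $\sigma$. The strict transform of $X$ is isomorphic to $X$ and has normal bundle $L$. Since $H^1(\OO_V)=0$, the map $H^0(V,\OO_V(X))\to H^0(X,L)$ is surjective.

So $|X|$ defines a morphism $V\to\PP^{374}$, and $X$ is the preimage of a hyperplane. This morphism is injective on $X$ and immersive along $X$, so it is an embedding near $X$. Its image $W$ is smooth along $X$. It is rational, so it is not a cone over $X$.
\end{proof}

\subsection{Non-extendability in degree greater than $1935$}

Let $W$ be the normalization of an extension of a Calabi-Yau threefold $X$ with $L^4\ge1935$. Let $g:W_1\to B_1$ and $d$ be as in Theorem \ref{fibration}, and write $L$ also for $-K_{W_1}$. The strict transform $X_1\subset W_1$ of $X$ is fibered over $B_1$ in curves of genus one and $L$-degree $d$. The surface $B_1$ is of Fano type \cite[Lemma 2.8]{PS}. In particular it is rational and klt, and $-K_{B_1}$ is big.

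We use the canonical bundle formula in the following form \cite{Amb}. Let $f:V\to R$ be a fibration of normal projective varieties and $D\ge0$. Assume that $(V,D)$ is klt over the generic point and that $K_V+D\sim_\QQ f^*N$. Then on every normal projective birational model $R'\to R$ we have $N\sim_\QQ K_{R'}+\Delta+M$. Here $M$ is the pushforward of a nef divisor from a higher model. The coefficient of a prime divisor $P$ in $\Delta$ is one minus the log canonical threshold, over the generic point of $P$, of the pullback of $P$ with respect to the crepant transform of $(V,D)$. For $R'=R$ the divisor $\Delta$ is effective.

\begin{lemma}\label{base}
We have $\vol(-K_{B_1})\le9$. If $d\le5$, equality holds only for $B_1=\PP^2$.
\end{lemma}

\begin{proof}
Let $B\to B_1$ be the minimal resolution. The formula for $X_1\to B_1$ gives $K_B+\Delta+M\equiv0$ with $M$ nef. The divisor $\Delta$ is effective by the negativity lemma. Let $P\subset B$ be a smooth rational curve with $P^2=-n\le-4$, and let $\gamma$ be its coefficient in $\Delta$. Intersecting with $P$ gives $\gamma\ge1-2/n\ge1/2$.

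Take the relatively minimal regular model of the genus one fibration over the generic point of $P$. Let $F$ be its special fiber, $m$ the multiplicity of $F$, and $t_0$ its log canonical threshold. The $3$-form $\Omega$ of $X$ is regular on this model. By Kodaira's formula its divisor is $(\frac{m-1}m+j)F$ for an integer $j\ge0$. Hence
$$\gamma=1-t_0-\tfrac{m-1}{m}-j .$$
For a fiber of type ${}_mI_b$ we have $t_0=1/m$ and $\gamma\le0$. For the types $II$, $III$, $IV$ we have $\gamma\le1/3$. So $m=1$ and $j=0$, and $F$ has type $I_b^*$, $IV^*$, $III^*$ or $II^*$. In the first case $\gamma=1/2$ and $n=4$.

Since $\Omega$ has order zero along the components of $F$ and $X$ is smooth, these components are divisors on $X$. As $L$ is ample on $X$, each geometric component of $F$ has $L$-degree at least one. So $d$ is at least the sum of their multiplicities. This sum is at least $6$ for $I_b^*$, and at least $12$ for the other three types. Therefore $n=4$ and $d=6$.

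It follows that either $B=\PP^2$, or $B$ has a birational morphism onto $\mathbb F_n$ with $n\le4$, and with $n\le3$ if $d\le5$. The anticanonical volume of $\mathbb F_n$ is $8$ for $n\le2$, is $25/3$ for $n=3$, and is $9$ for $n=4$. Since $\vol(-K_{B_1})=\vol(-K_B)\le\vol(-K_{\mathbb F_n})$, the lemma follows.
\end{proof}

Let $C\subset B_1$ be a general member of a very ample linear system. Put $W_C=g^{-1}(C)$, and let $S$ be the fiber over a general point $b\in C$. Set
$$c=C^2,\qquad\chi=-K_{B_1}\cdot C>0,\qquad\tau=\max\{t: L-tW_C\text{ is pseudoeffective}\}.$$
For rational $s\ge0$, let $\DD(s)$ be the set of restrictions to $S$ of the effective divisors $D\sim_\QQ L-sS$ on $W_C$ which do not contain $S$. The set $\DD(0)$ contains the general hyperplane sections of $S$. For rational $a\in[0,1]$ we have $a\DD(s)+(1-a)\DD(s')\subseteq\DD(as+(1-a)s')$.

\begin{lemma}\label{nonklt}
If $s>\chi$ and $D_S\in\DD(s)$, then $(S,D_S)$ is not klt.
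\end{lemma}

\begin{proof}
Otherwise, by inversion of adjunction, $(W_C,D)$ is klt over the generic point of $C$. The divisor $K_{W_C}+D$ is $\QQ$-linearly equivalent to the pullback of a divisor of degree $c-s=\deg K_C+\chi-s$. The canonical bundle formula then gives $\chi-s\ge0$.
\end{proof}

\begin{proposition}\label{slice}
With $\theta=\tau c/\chi$ and $v$ running through the valuations on $S$, we have
$$L^4\le\frac{\chi^2}{c}\max\Big\{36,\ \sup_vJ_\theta(v)\Big\}.$$
\end{proposition}

\begin{proof}
Let $m$ be divisible, and let $r_j$ be the dimension of the image of $H^0(W_C,mL-jS)$ in $H^0(S,mL)$. Let $q$ be the genus of $C$. The divisor $iC|_C-(ic-q)b$ has degree $q$, so it is linearly equivalent to an effective divisor. Filtering by the order of vanishing along $W_C$ and then along $S$, we get
\begin{equation}\label{count}
h^0(W_1,mL)\le\sum_{0\le i\le\tau m}\ \sum_{j\ge ic-q}r_j\le\sum_{j\ge0}\min\{j/c,\ \tau m\}\,r_j+O(m^3).
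\end{equation}
Fix a rational $\chi'>\chi$. If $\DD(s)$ is empty for all $s>\chi'$, then \eqref{count} gives $L^4\le6d\chi'^2/c\le36\chi'^2/c$.

Otherwise choose a rational $s_0\in(\chi,\chi')$. The linear systems defining $\DD(s_0)$ give a graded sequence of base ideals $\mathfrak a_\bullet$ on the minimal resolution of $S$. By Lemma \ref{nonklt} its log canonical threshold is at most $1$. This threshold equals $\inf_EA_E/\ord_E(\mathfrak a_\bullet)$ by \cite[\S2]{JM}. So there is a valuation $v$ for which the function
$$\varphi(s)=\inf\{v(D_S):D_S\in\DD(s)\}$$
satisfies $\varphi(s_0)\ge s_0/\chi'$. The function $\varphi$ is convex and $\varphi(0)=0$, so $\varphi(\chi')\ge1$. A supporting line at $\chi'$ gives
$$\varphi(\chi'u)\ge1+(u-1)/\kappa\qquad\text{for some }\kappa\in(0,1].$$
The sections counted by $r_j$ have $v\ge m\varphi(j/m)$. Put $\vol(t)=d$ for $t<0$, substitute $j=m\chi'u$ in \eqref{count}, and let $m\to\infty$. We obtain
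$$L^4\le\frac{\chi'^2}{c}\cdot12\int_0^\infty\min\{u,\theta\}\vol\Big(1+\frac{u-1}\kappa\Big)\,du .$$
Let $\Psi(x)=12\int_0^x\min\{u,\theta\}\,du$, and let $\rho$ be the measure $-\vol'(t)\,dt$, of total mass $d$. The factor following $\chi'^2/c$ equals $\int\Psi(1-\kappa+\kappa t)\,\rho(dt)$. Since $\Psi$ is convex, this is at most
$$(1-\kappa)\,d\,\Psi(1)+\kappa\int\Psi(t)\,\rho(dt)\le36(1-\kappa)+\kappa J_\theta(v).$$
Now let $\chi'\to\chi$.
\end{proof}

\begin{theorem}\label{bound}
An extendable Calabi-Yau threefold has degree at most $1935$.
\end{theorem}

\begin{proof}
We may assume that $L^4\ge1935$. Let the ray of $C$ approach the ray of the positive part of $-K_{B_1}$. Then $\chi^2/c$ tends to $\vol(-K_{B_1})$. Propositions \ref{slice} and \ref{dP} and Lemma \ref{base} give
\[L^4\le215\vol(-K_{B_1})\le215\cdot9=1935.\qedhere\]
\end{proof}

\subsection{The threefolds of maximal degree}

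\begin{theorem}\label{equality}
An extendable Calabi-Yau threefold $X$ of degree $1935$ is a smooth Weierstrass fibration over $\PP^2$, and its hyperplane class is $5\sigma+18h$.
\end{theorem}

\begin{proof}
Equality in the last proof forces $d=5$, by Proposition \ref{dP}(1), and then $B_1=\PP^2$, by Lemma \ref{base}. Take for $C$ a line, so that $c=1$ and $\chi=3$. Propositions \ref{slice} and \ref{dP}(2) give $\theta\ge6$, that is, $\tau\ge18$. Since $W_1$ is a Mori dream space, there is an effective divisor $D\sim_\QQ L-18W_C$.

For a general fiber $S$ we have $D|_S\in\DD(18)$. Apply Lemma \ref{nonklt} to convex combinations of $D|_S$ and a general hyperplane section. This shows that the log canonical threshold of $D|_S$ is at most $1/6$. By Proposition \ref{dP}(3), $D|_S$ is five times a line. Hence $D$ has a single horizontal component, with coefficient $5$. This component cuts out a rational section $\sigma$ of $X_1\to\PP^2$.

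Let $X_w\to\PP^2$ be the minimal Weierstrass model with zero section $\sigma$. Over every curve in $\PP^2$ there is a divisor of $X_1$, and $\Omega$ has order zero along it. So $m=1$ and $j=0$ over every curve, in the notation of the proof of Lemma \ref{base}. Thus $\Omega$ trivializes the dualizing sheaf of $X_w$. The Weierstrass coefficients therefore have degrees $12$ and $18$, and $5\sigma+18h$ is ample of degree $1935$ on $X_w$.

Since $X$ is smooth and crepant to $X_w$, the map $X\dashrightarrow X_w$ is a birational contraction. The divisors it contracts have discrepancy zero. They therefore lie over $\Sing X_w$, which is disjoint from $\sigma$. So the pullback of $5\sigma+18h$ to $X$ is $5\sigma+18h_X$, where $h_X$ is the strict transform of the preimage of a general line. This divisor has the same section ring as $5\sigma+18h$ on $X_w$.

Transport the relation $L\sim_\QQ D+18W_C$ to $W$ and restrict it to $X$. We get
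$$L\sim_\QQ5\sigma+18h_X+R\qquad\text{with }R\ge0 .$$
If $R\ne0$, then $1935=\vol(L-R)\le(L-\varepsilon R)^3<L^3$ for small $\varepsilon>0$, which is false. So $R=0$. The varieties $X$ and $X_w$ are then the $\operatorname{Proj}$ of the same ring, and $X\cong X_w$. Finally, a smooth Weierstrass Calabi-Yau threefold over $\PP^2$ is simply connected, so $L\sim5\sigma+18h$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In (1), a general anticanonical section of $W$ is a Calabi-Yau threefold. The fourfold $W$ is rationally connected, so it is not a cone over this section, and Theorem \ref{bound} applies.

For sharpness, take $X$ and $W$ from Proposition \ref{example}. The sections $1,x,y,x^2,xy$ have pole orders $0,2,3,4,5$ along $\sigma$. Every integer in $\{0,2,3,\dots,5m\}$ is a sum of $m$ of these orders, so $X$ is projectively normal. Hence so is $W$, and Lemma \ref{fano} shows that $W$ satisfies the hypotheses of (1).

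In (2), a smooth fiber of a smoothing would be an extension of a deformation of $X$. This contradicts Theorem \ref{bound}.
\end{proof}

\begin{thebibliography}{BCHM}
\bibitem[Amb]{Amb} F. Ambro, \emph{Shokurov's boundary property}, J. Differential Geom. 67 (2004).
\bibitem[BM]{BM} P. Bangere, J. Mukherjee, \emph{Extendability of projective varieties via degeneration to ribbons with applications to Calabi-Yau threefolds}, arXiv:2409.03960.
\bibitem[BY]{BY} P. Bie, Z. Yu, \emph{Sharp anticanonical volume bounds for Gorenstein Fano fourfolds of Picard number one}, arXiv:2610.09419.
\bibitem[Bir]{Bir} C. Birkar, \emph{Anticanonical volumes of Fano 4-folds}, in: Birational Geometry, K\"ahler-Einstein Metrics and Degenerations, Springer, 2023.
\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
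\bibitem[BMc]{BMc} F. Bogomolov, M. McQuillan, \emph{Rational curves on foliated varieties}, in: Foliation Theory in Algebraic Geometry, Springer, 2016.
\bibitem[CLM]{CLM} C. Ciliberto, A. F. Lopez, R. Miranda, \emph{Projective degenerations of $K3$ surfaces, Gaussian maps, and Fano threefolds}, Invent. Math. 114 (1993).
\bibitem[Dol]{Dol} I. Dolgachev, \emph{Classical Algebraic Geometry}, Cambridge Univ. Press, 2012.
\bibitem[Fuj]{Fuj} T. Fujita, \emph{On K\"ahler fiber spaces over curves}, J. Math. Soc. Japan 30 (1978).
\bibitem[HW]{HW} F. Hidaka, K. Watanabe, \emph{Normal Gorenstein surfaces with ample anti-canonical divisor}, Tokyo J. Math. 4 (1981).
\bibitem[Ish]{Ish} S. Ishii, \emph{Quasi-Gorenstein Fano 3-folds with isolated non-rational loci}, Compositio Math. 77 (1991).
\bibitem[JZZ]{JZZ} C. Jiang, T. Zhang, Y. Zou, \emph{A canonical Fano threefold has degree $\le72$}, arXiv:2510.06856.
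\bibitem[JM]{JM} M. Jonsson, M. Musta\c t\u a, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier 62 (2012).
\bibitem[Kar]{Kar} I. Karzhemanov, \emph{On Fano threefolds with canonical Gorenstein singularities}, Sb. Math. 200 (2009).
\bibitem[KST]{KST} S. Kebekus, L. Sol\'a Conde, M. Toma, \emph{Rationally connected foliations after Bogomolov and McQuillan}, J. Algebraic Geom. 16 (2007).
\bibitem[KLM]{KLM} A. L. Knutsen, A. F. Lopez, R. Mu\~noz, \emph{On the extendability of projective surfaces and a genus bound for Enriques-Fano threefolds}, J. Differential Geom. 88 (2011).
\bibitem[KM]{KM} J. Koll\'ar, S. Mori, \emph{Birational Geometry of Algebraic Varieties}, Cambridge Univ. Press, 1998.
\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer, 2004.
\bibitem[Lop]{Lop} A. F. Lopez, \emph{On the extendability of projective varieties: a survey}, with an appendix by T. Dedieu, arXiv:2102.04431.
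\bibitem[LZ]{LZ} K. Lyu, K. Zhang, \emph{Quantized volume comparison for Fano manifolds, II}, arXiv:2608.17397.
\bibitem[PW]{PW} J. Park, J. Won, \emph{Log-canonical thresholds on del Pezzo surfaces of degrees $\ge2$}, Nagoya Math. J. 200 (2010).
\bibitem[Pro]{Pro} Yu. Prokhorov, \emph{On the degree of Fano threefolds with canonical Gorenstein singularities}, Sb. Math. 196 (2005).
\bibitem[PS]{PS} Yu. Prokhorov, V. Shokurov, \emph{Towards the second main theorem on complements}, J. Algebraic Geom. 18 (2009).
\bibitem[RS]{RS} G. V. Ravindra, V. Srinivas, \emph{The Grothendieck-Lefschetz theorem for normal projective varieties}, J. Algebraic Geom. 15 (2006).
\end{thebibliography}

\end{document}
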